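\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{\hspace{\parindent}\bf Theorem}[section]
\newtheorem{Lemma}{\hspace{\parindent}\bf Lemma}[section]
\newtheorem{Proposition}{\hspace{\parindent}\bf Proposition}[section]
\newtheorem{Corollary}{\hspace{\parindent}\bf Corollary}[section]
\newtheorem{Definition}{\hspace{\parindent}\bf Definition}[section]
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill$\square$\vspace{0.3cm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PV}{\mathop{\rm P.V.}}

\begin{document}

\title{\textbf{Uniqueness, concavity and optimal asymptotics for the porous medium equation with fractional pressure}}
\author{Claude}
\date{Autonomous unpublished manuscript}
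\maketitle

\begin{abstract}
We study the porous medium equation with fractional pressure,
$$
\partial_tu=\nabla\cdot\big(u\nabla(-\Delta)^{\sigma/2-1}u\big),\qquad 0<\sigma<2,
$$
in dimension $N\ge2$, with bounded, compactly supported, nonnegative data $f$. If $f^{1/\sigma}$ is concave on its convex support, we show that the weak solution is unique for all times and keeps this concavity. For arbitrary data, we show that every weak solution approaches the Barenblatt solution with the same mass and center of mass at the rate $t^{-2/(N+2)}$ in $L^1$. This rate is optimal, and it comes with a corresponding bound for the support. Both results rest on a one-sided comparison principle, although the flow does not preserve order.
\end{abstract}

\section{Introduction}\label{sect-introduction}

The subject of this paper is the uniqueness and the large time behaviour of solutions to the problem
\begin{equation}\label{eq:main}
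\left\{
\begin{array}{ll}
\partial_tu=\nabla\cdot(u\nabla p),\quad p=(-\Delta)^{\sigma/2-1}u, & \qquad x\in\R^N,\; t>0,\\[3mm]
u(x,0)=f(x)\ge0, & \qquad x\in\R^N.
\end{array}
\right.
\end{equation}
Throughout, $N\ge2$, $0<\sigma<2$, and $f$ is bounded and compactly supported. The equation was proposed by Caffarelli and V\'azquez \cite{cv1}; see also Biler, Imbert and Karch \cite{bik}. Together with $\partial_tu+(-\Delta)^{\sigma/2}\varphi(u)=0$, it is one of the two basic models of nonlinear fractional diffusion \cite{survey}. Weak solutions exist and have compact support \cite{cv1}, they are H\"older continuous \cite{csv,cv3}, and they converge for large times to an explicit self-similar solution of Barenblatt type \cite{cv2,bik}.

The second model preserves order and generates an $L^1$ contraction, and its theory is built on these facts \cite{pqrv2}. De Pablo, Quir\'os, Rodr\'{\i}guez and V\'azquez \cite{pqrv3} transferred this theory, in the logarithmic case, to a one-dimensional transport equation with nonlocal velocity, and proposed to explore further the relation between both kinds of problems. Equation \eqref{eq:main} is of both kinds at once, since it reads
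$$
\partial_tu-\nabla p\cdot\nabla u+u\,(-\Delta)^{\sigma/2}u=0.
$$
The transport term destroys the comparison principle \cite{cv1}. On the line one can still pass to an order preserving equation, by integrating in $x$, or use the displacement convexity of the energy. This gives uniqueness \cite{bkm,cfp} and rates of convergence \cite{chsv}. Neither device is available if $N\ge2$.

For this reason uniqueness and rates of convergence have remained open problems in several dimensions; see \cite{survey,chsv,lms}. The uniqueness results that we know of require a Lipschitz velocity field or smooth solutions on a short time interval \cite{Duerinckx,ChoiJeong}. They do not cover even the Barenblatt solution, whose velocity is only H\"older continuous. More is known at the endpoints: see \cite{bll,sv} for $\sigma=0$, and \cite{ct,Otto,Seis} for $\sigma=2$, which is the quadratic porous medium equation.

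We solve the problem of the rate for all $N\ge2$, all $\sigma\in(0,2)$ and all data in our class. We also prove global uniqueness when $f^{1/\sigma}$ is concave on its convex support. This class involves no smoothness, symmetry or smallness; it contains, for instance, the characteristic function of every convex body. Uniqueness for arbitrary data is not settled here.

Our starting point is that the diffusion and the transport terms can be merged into one integral operator, whose kernel is a positive multiple of the \emph{tangent plane to $u^{1/\sigma}$}. Hence functions with concave $1/\sigma$-th power can serve as upper barriers for all solutions. Moreover, any mass missing below such a barrier allows it to be lowered. We have no corresponding lower barriers, but conservation of mass takes their place.

Upper barriers were used in \cite{cv1} and by Imbert \cite{Imbert} to prove finite propagation, with barriers that move fast enough to absorb the nonlocal drift. Here the drift is not treated as an error. For $\sigma=2$, the preservation of root concavity is a theorem of Daskalopoulos, Hamilton and Lee \cite{dhl}. The idea that the concave envelope of a solution is a subsolution is due to Alvarez, Lasry and Lions \cite{all}, for local equations with a comparison principle.

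\section{Preliminaries and main results}\label{sect-main.results}

We write $\Lambda^\sigma=(-\Delta)^{\sigma/2}$, $K=(-\Delta)^{\sigma/2-1}$ and $\D=\nabla K$, so that $\nabla\cdot\D=-\Lambda^\sigma$. If $k(z)=C_{N,\sigma}|z|^{-N-\sigma}$ is the kernel of the fractional Laplacian, then
$$
\begin{aligned}
\Lambda^\sigma\phi(x)&=\PV\int k(y-x)\big(\phi(x)-\phi(y)\big)\,dy,\\
\D\phi(x)&=\frac1\sigma\PV\int k(y-x)\,(y-x)\big(\phi(y)-\phi(x)\big)\,dy.
\end{aligned}
$$
Principal values are limits of integrals over annuli centered at $x$. Adding both formulas we obtain, for regular functions,
\begin{equation}\label{eq:J}
\begin{gathered}
\nabla\cdot(b\,\D\phi)(x)=\PV\int J_b(x,y)\big(\phi(y)-\phi(x)\big)\,dy,\\
J_b(x,y)=k(y-x)\Big(b(x)+\frac1\sigma\nabla b(x)\cdot(y-x)\Big).
\end{gathered}
\end{equation}
If $b=\varrho^\sigma$, the last factor equals $\varrho(x)^{\sigma-1}\big(\varrho(x)+\nabla\varrho(x)\cdot(y-x)\big)$. This is the tangent plane mentioned above.

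\begin{Definition}\label{def:weak}
A bounded function $u\ge0$, continuous for $t>0$, is a \emph{weak solution} to problem \eqref{eq:main} if:
\begin{itemize}
\item $u\in C([0,\infty):L^1(\R^N))\cap L^2_{\rm loc}((0,\infty):H^{\sigma/2}(\R^N))$;
\item $\partial_tu=\nabla\cdot(u\,\D u)$ in the sense of distributions;
\item $u(\cdot,0)=f$.
\end{itemize}
\end{Definition}

This is the natural energy class. Solutions are constructed in \cite{cv1}, and their continuity is proved in \cite{csv} for $\sigma\ne1$ and in \cite{cv3} for $\sigma=1$. Our proofs use nothing about a solution beyond Definition \ref{def:weak}. Since $\D u\in L^2_{\rm loc}((0,\infty):H^{1-\sigma/2})$, the flux is integrable in space, and mass is conserved.

\begin{Definition}
A bounded function $\phi\ge0$ is \emph{root concave} if there is a bounded convex set on which $\phi^{1/\sigma}$ is concave and outside which $\phi=0$.
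\end{Definition}

Our first result is the following.

\begin{Theorem}\label{th:uniqueness}
Let $f$ be root concave. Then problem \eqref{eq:main} has exactly one weak solution $u$. Moreover:
\begin{enumerate}
\item[\rm (i)] $u(\cdot,t)$ is root concave for every $t>0$; in particular, its positivity set is convex;
\item[\rm (ii)] every weak solution $\widetilde u$ with initial datum $\widetilde f\le f$ satisfies $\widetilde u\le u$.
\end{enumerate}
\end{Theorem}

It follows from a monotonicity property valid for all data, which replaces the $L^1$ contraction. Given a bounded, compactly supported $\phi\ge0$, let $\T[\phi]$ be the set of affine functions $T$ such that $\phi\le T_+^\sigma$ a.e. We define the \emph{envelope} of $\phi$ by
$$
\E[\phi](x)=\inf\{T_+^\sigma(x):\ T\in\T[\phi]\}.
$$
Up to null sets, this is the least root concave function above $\phi$.

\begin{Theorem}\label{th:envelope}
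Let $u_1,u_2$ be weak solutions, with arbitrary initial data. Then
$$
\int_{\R^N}\E\big[\max\{u_1(\cdot,t),u_2(\cdot,t)\}\big]\,dx
$$
is a non-increasing function of $t\in[0,\infty)$.
\end{Theorem}

We turn to the large time behaviour. For $\varepsilon\ge0$ put
$$
V_\varepsilon(x)=a\,(1+\varepsilon-|x|^2)_+^{\sigma/2},\qquad
a=\frac{N\,\Gamma(N/2)}{2^\sigma\,\Gamma(1+\sigma/2)\,\Gamma((N+\sigma)/2)}.
$$
It is well known that $\Lambda^\sigma V_\varepsilon=N$ where $V_\varepsilon>0$; see \eqref{eq:dkk}. By radial symmetry,
\begin{equation}\label{eq:DV}
\D V_\varepsilon=-x\qquad\text{for }|x|^2\le1+\varepsilon.
\end{equation}
The Barenblatt solution with mass $M$ is
$$
\U_M(x,t)=\frac a{(N+\sigma)t}\big(R_M(t)^2-|x|^2\big)_+^{\sigma/2},\qquad R_M(t)=c_{N,\sigma}(Mt)^{\frac1{N+\sigma}}.
$$

\begin{Theorem}\label{th:rate}
Let $u$ be any weak solution to problem \eqref{eq:main}, where $f$ has mass $M>0$ and center of mass $x_0$. There is a constant $C$ such that, for $t\ge1$:
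\begin{enumerate}
\item[\rm (i)] $u(x,t)\le\U_{M(t)}(x-x_0,t)$ for all $x$, where $M(t)=M+Ct^{-\frac2{N+2}}$;
\item[\rm (ii)] $\|u(\cdot,t)-\U_M(\cdot-x_0,t)\|_1\le Ct^{-\frac2{N+2}}$;
\item[\rm (iii)] $u(x,t)=0$ if $|x-x_0|\ge R_M(t)+Ct^{\frac1{N+\sigma}-\frac2{N+2}}$.
\end{enumerate}
There are data for which $\liminf_{t\to\infty}t^{\frac2{N+2}}\|u(\cdot,t)-\U_M(\cdot-x_0,t)\|_1>0$.
\end{Theorem}

Thus the optimal rate does not depend on $\sigma$. Observe also that the error term in (iii) tends to zero.

\medskip

{\sc Plan of the paper. } Section \ref{sect-barriers} contains the comparison with concave barriers. Theorems \ref{th:uniqueness} and \ref{th:envelope} are proved in Section \ref{sect-uniqueness}, and Theorem \ref{th:rate} in Section \ref{sect-asymptotics}. A geometric lemma and the computation of a spectrum are left to two appendixes.

\section{Upper barriers}\label{sect-barriers}

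In this section $u$ is an arbitrary weak solution, and $0\le t_0<t_1$.

\subsection{Positive barriers}

We begin with an inequality of Kato type. It applies directly to weak solutions, so no approximation scheme is involved.

\begin{Lemma}\label{lem:kato}
Let $b>0$ be defined in $\R^N\times[t_0,t_1]$, of class $C^{1,1}$ in $x$ and $C^1$ in $t$, with
$$
|\nabla b|+|D^2b|\le Cb,\qquad b+|\partial_tb|\le Ce^{-|x|/C}.
$$
Let $r>0$ be such that $J_b(x,y)\ge0$ for $|x-y|\le r$. Assume that $u\le b$ at time $t_0$, and that
\begin{equation}\label{eq:kato.hyp}
\partial_tb\ge\nabla\cdot(b\,\D b)-\int_{|y-x|>r}J_b(x,y)\,(b-u)_+(y)\,dy
\end{equation}
at the points $(x,t)$ where $u>b$. Then $u\le b$ for $t_0\le t\le t_1$.
\end{Lemma}

\noindent{\it Proof. } Put $w=u-b$, $q=\D u$ and $S=\nabla\cdot(b\,\D b)-\partial_tb$. Then
$$
\partial_tw=\nabla\cdot(wq)+\nabla\cdot(b\,\D w)+S.
$$
Let $\beta$ be smooth and convex, with $\beta(s)=0$ for $s\le0$ and $\beta'(s)=1$ for $s\ge\delta$. The function $\omega(s)=s\beta'(s)-\beta(s)$ is non-decreasing, and $0\le\omega(s)\le\min\{s_+,\delta\}$.

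\medskip

\noindent{\sc Step 1.} We claim that, as distributions in $(t_0,t_1)$,
\begin{equation}\label{eq:chain}
\frac d{dt}\int\beta(w)=-\langle\Lambda^\sigma u,\omega(w)\rangle+\langle\nabla\cdot(b\,\D w),\beta'(w)\rangle+\int\beta'(w)S,
\end{equation}
where the brackets denote the duality between $H^{-\sigma/2}$ and $H^{\sigma/2}$. Let the subscript $h$ stand for convolution in $x$ with a mollifier $\rho_h$. We multiply the mollified equation by $\beta'(w_h)$. The only delicate term is
$$
\int\beta'(w_h)\nabla\cdot(wq)_h=-\int\omega(w_h)\Lambda^\sigma u_h-\int\beta''(w_h)\nabla w_h\cdot\big((wq)_h-w_hq_h\big).
$$
As in \cite{cet}, we write
$$
\big((wq)_h-w_hq_h\big)(x)=\int\rho_h(z)\big(w(x-z)-w_h(x)\big)\big(q(x-z)-q(x)\big)\,dz.
$$
The $L^2$ norm of this function is at most $Ch^{1-\sigma/2}\|w\|_\infty\|q\|_{H^{1-\sigma/2}}$, while $h^{1-\sigma/2}\|\nabla w_h\|_2\to0$ in $L^2_{\rm loc}(t_0,t_1)$. So the commutator disappears in the limit. The other terms converge, because $\omega(w_h)$ and $\beta'(w_h)$ converge weakly in $L^2_{\rm loc}(H^{\sigma/2})$ and the factors paired with them converge strongly in $L^2_{\rm loc}(H^{-\sigma/2})$.

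\medskip

\noindent{\sc Step 2.} Since $\omega$ is monotone, $\langle\Lambda^\sigma w,\omega(w)\rangle\ge0$. Hence the first term on the right of \eqref{eq:chain} is at most $\|\Lambda^\sigma b\|_\infty\int\min\{w_+,\delta\}$.

For the second term, suppose first that $w\in C_0^\infty$. We subtract from it the integral of $\nabla\cdot(b\,\D\beta(w))$, which is zero. By \eqref{eq:J}, the term equals $-\int\PV\int J_bB\,dy\,dx$, where
$$
B(x,y)=\beta(w(y))-\beta'(w(x))w(y)+\omega(w(x)).
$$
Convexity gives $B\ge0$, so the region $|x-y|\le r$ may be discarded. We may also discard $\omega(w(x))$, because $\PV\int_{|y-x|>r}J_b\,dy=b(x)\int_{|z|>r}k\ge0$. Therefore
$$
\langle\nabla\cdot(b\,\D w),\beta'(w)\rangle\le\iint_{|x-y|>r}J_b(x,y)\big(\beta'(w(x))w(y)-\beta(w(y))\big)\,dy\,dx.
$$
In this region $|J_b(x,y)|\le C_rb(x)$. Thus the inequality extends by density to $w\in H^{\sigma/2}\cap L^1$. As $\delta\to0$ the last parenthesis tends to
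$$
-\chi_{\{w(x)\le0\}}\,w_+(y)-\chi_{\{w(x)>0\}}\,(b-u)_+(y).
$$
We conclude that
$$
\frac d{dt}\int w_+\le C\int w_++\int_{\{w>0\}}\Big(S-\int_{|y-x|>r}J_b(x,y)(b-u)_+(y)\,dy\Big)dx.
$$
The last integral is nonpositive by \eqref{eq:kato.hyp}, and Gronwall's lemma gives $w_+=0$. \qed

\subsection{Barriers with a free boundary}

We say that a smooth function $g$ in $\R^N\times[t_0,t_1]$ is \emph{admissible} if it is concave in $x$ and
$$
|\nabla g|+|D^2g|\le C,\qquad|\partial_tg|\le C(1+|x|),\qquad g\le C-|x|/C.
$$
Our barriers are $b=g_+^\alpha$, with $g$ admissible and $\alpha=\sigma$ or $\alpha=\sigma/2$. We associate to them the quantities
$$
\begin{aligned}
F&=\sigma\nabla g\cdot\D b-\frac\sigma\alpha\,g_+\Lambda^\sigma b,\\
G_r[u]&=\int_{|y-x|>r}k(y-x)\Big(\frac\sigma\alpha\,g_+(x)+\nabla g(x)\cdot(y-x)\Big)(b-u)_+(y)\,dy,
\end{aligned}
$$
where the last term of $F$ is taken to be zero if $g\le0$. By concavity, the large parenthesis is at least $g(y)$, so the integrand of $G_r[u]$ is nonnegative. For $r>0$ the function $G_r[u]$ is continuous in $(x,t)$. It increases to $G_0[u]\in[0,\infty]$ as $r\to0$.

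\begin{Proposition}\label{prop:barrier}
The function $F$ is continuous. It is bounded in terms of $\sup g$, $\|\nabla g\|_\infty$, $\|D^2g\|_\infty$ and the diameter of the support of $b$. If $u\le b$ at time $t_0$, and there are $r,\eta>0$ such that
\begin{equation}\label{eq:barrier.hyp}
\sigma\,\partial_tg\ge F-G_r[u]+\eta\qquad\text{wherever }u>b,
\end{equation}
then $u\le b$ for $t_0\le t\le t_1$.
\end{Proposition}

\noindent{\it Proof. } We attach an exponential tail to $b$. For $0<\ell<1$ let
$$
\Phi(s)=s^\alpha\quad\text{if }s\ge\ell,\qquad\Phi(s)=\ell^\alpha e^{\alpha(s/\ell-1)}\quad\text{if }s\le\ell.
$$
Put $b_\ell=\Phi(g)$ and $d=\max\{g,\ell\}$, so that $\Phi'(g)=\alpha b_\ell/d$. Then $b_\ell\ge b$, with equality where $g\ge\ell$. Moreover, $b_\ell\to b$ in $L^1\cap L^\infty$ as $\ell\to0$, and $b_\ell$ is bounded in $C^{\sigma/2}$, uniformly in time. Since $\sigma/2>\sigma-1$, it follows that $\D b_\ell\to\D b$ uniformly.

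For a small constant $c$, we have $|D^2b_\ell|\le Cd(x)^{\sigma/2-2}$ in the ball with center $x$ and radius $cd(x)$. Using this bound inside the ball and the H\"older bound outside, we get $|d\,\Lambda^\sigma b_\ell|\le Cd^{1-\sigma/2}$. In addition, $\Lambda^\sigma b_\ell\to\Lambda^\sigma b$ uniformly on each set $\{g\ge\delta\}$, $\delta>0$. Hence the continuous functions
$$
F_\ell=\sigma\nabla g\cdot\D b_\ell-\frac\sigma\alpha\,d\,\Lambda^\sigma b_\ell
$$
converge uniformly to $F$. This proves the statements about $F$.

We now apply Lemma \ref{lem:kato} to $b_\ell$, with radius $c\ell$. After division by $\Phi'(g)/\sigma$, condition \eqref{eq:kato.hyp} becomes
$$
\sigma\,\partial_tg\ge F_\ell-\int_{|y-x|>c\ell}k(y-x)\Big(\frac\sigma\alpha\,d(x)+\nabla g(x)\cdot(y-x)\Big)(b_\ell-u)_+(y)\,dy.
$$
The large parenthesis is again at least $g(y)$. If $c\ell\le r$, the part of the integral where $g(y)\ge0$ is at least $G_r[u]$. The part where $g(y)<0$ is at least
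$$
-C\ell^{-\sigma}\sup_{s<0}|s|\Phi(s)\ge-C\ell^{1+\alpha-\sigma},
$$
which tends to zero. Since $\{u>b_\ell\}\subset\{u>b\}$, hypothesis \eqref{eq:barrier.hyp} implies \eqref{eq:kato.hyp} for small $\ell$. Thus $u\le b_\ell$, and we let $\ell\to0$. \qed

\begin{Corollary}\label{cor:short}
Let $g$ be admissible, and assume that $u\le b=g_+^\alpha$ at time $t_0$.
\begin{enumerate}
\item[\rm (i)] There is a constant $C$, depending only on the bounds for $g(\cdot,t_0)$, such that $u(\cdot,t)\le\big(g(\cdot,t_0)+C(t-t_0)\big)_+^\alpha$ for $0\le t-t_0\le1/C$.
\item[\rm (ii)] Let $Z$ be a compact set which contains the limit of every convergent sequence $x_j$ such that $u(x_j,t_j)>b(x_j,t_j)$ for some $t_j\downarrow t_0$. For instance, $Z=\{g(\cdot,t_0)\ge0\}$. If
$$
\sigma\,\partial_tg>F-G_0[u]\qquad\text{on }Z\times\{t_0\},
$$
then $u\le b$ on some time interval $[t_0,t_0+\delta]$, $\delta>0$.
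\end{enumerate}
\end{Corollary}

\noindent{\it Proof. } The functions $F$ associated to $g(\cdot,t_0)+s$, $0\le s\le1$, are uniformly bounded, and $G_r[u]\ge0$. This gives (i), which also justifies the example in (ii).

To prove (ii) we use compactness and the monotonicity in $r$. There are $r,\eta>0$ for which the inequality in \eqref{eq:barrier.hyp} holds in a neighbourhood of $Z\times\{t_0\}$. By (i) and the choice of $Z$, this neighbourhood contains all the points where $u>b$ with $t$ close to $t_0$. \qed

\subsection{Barenblatt barriers}

Let $u\not\equiv0$. Replacing $u$ by $\kappa u(x,\kappa t)$, we may assume that its mass is $M=\int V_0$. We pass to self-similar variables,
\begin{equation}\label{eq:rescaling}
u(x,t)=L^{-N}v(x/L,\tau),\qquad L=e^\tau=\big(1+(N+\sigma)t\big)^{\frac1{N+\sigma}}.
\end{equation}
The equation becomes
\begin{equation}\label{eq:v}
\partial_\tau v=\nabla\cdot\big(v(\D v+x)\big),\qquad v(\cdot,0)=f,
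\end{equation}
and every $V_\varepsilon$ is a stationary solution, by \eqref{eq:DV}. If $v\le V_\varepsilon$ and $|x|^2\le1+\varepsilon$, we define
$$
I_\varepsilon[v](x)=\int k(y-x)\,(1+\varepsilon-x\cdot y)\,(V_\varepsilon-v)(y)\,dy\in[0,\infty].
$$

\begin{Corollary}\label{cor:barenblatt}
Let $\varepsilon(\tau)$ be smooth and positive for $\tau\ge\tau_0$, and let $v(\cdot,\tau_0)\le V_{\varepsilon(\tau_0)}$. Assume that, at each time at which $v\le V_\varepsilon$,
\begin{equation}\label{eq:I.hyp}
I_\varepsilon[v](x)>-\frac\sigma2\,\varepsilon'\qquad\text{for all }|x|^2\le1+\varepsilon.
\end{equation}
Then $v(\cdot,\tau)\le V_{\varepsilon(\tau)}$ for every $\tau\ge\tau_0$.
\end{Corollary}

\noindent{\it Proof. } On bounded time intervals, $b=L^{-N}V_{\varepsilon(\tau)}(x/L)$ has the form $g_+^{\sigma/2}$. Here $g$ is a paraboloid, which becomes admissible after a modification outside a large ball. In the rescaled variables, where $P=1+\varepsilon-|x|^2$ is positive, we have
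$$
\begin{gathered}
\partial_\tau V_\varepsilon-\nabla\cdot\big(V_\varepsilon(\D V_\varepsilon+x)\big)=aP^{\sigma/2-1}\,\frac\sigma2\,\varepsilon',\\
J_{V_\varepsilon}(x,y)=aP^{\sigma/2-1}\,k(y-x)(1+\varepsilon-x\cdot y).
\end{gathered}
$$
Hence $\sigma\partial_tg-F$ and $G_0[u]$ are obtained from $\sigma\varepsilon'/2$ and $I_\varepsilon[v]$ by multiplication by the same positive function of time. This remains true on the boundary of the ball, since $F$ and $G_r[u]$ are continuous.

By Corollary \ref{cor:short}-(ii), if $v\le V_\varepsilon$ at some time, then the inequality persists for a while. The set of times at which it holds is closed, and the result follows. \qed

We measure the distance to equilibrium by the \emph{excess}
$$
e(\tau)=\min\{\varepsilon\ge0:\ v(\cdot,\tau)\le V_\varepsilon\}.
$$
It is finite at $\tau=0$. A first decay estimate is now immediate.

\begin{Proposition}\label{prop:first.rate}
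There is $\gamma_0=\gamma_0(N,\sigma)>0$ such that
$$
e(\tau)\le e(\tau_0)\exp\big(-\gamma_0(\tau-\tau_0)\big),\qquad0\le\tau_0\le\tau.
$$
In particular, the support of $u$ remains bounded on bounded time intervals.
\end{Proposition}

\noindent{\it Proof. } If $|x|^2,|y|^2\le1+\varepsilon$, then $1+\varepsilon-x\cdot y\ge|x-y|^2/2$. Put $m=(N+\sigma)/2>1$. Since $\int(V_\varepsilon-v)=M((1+\varepsilon)^m-1)$, we get
$$
I_\varepsilon[v]\ge c_0(1+\varepsilon)^{1-m}\big((1+\varepsilon)^m-1\big)\ge c_0\varepsilon.
$$
So \eqref{eq:I.hyp} holds for $\varepsilon=\varepsilon_0\exp(-c_0(\tau-\tau_0)/\sigma)$ and any $\varepsilon_0>e(\tau_0)$. \qed

\section{Uniqueness and concavity}\label{sect-uniqueness}

We first collect some facts about envelopes. Let $\phi\not\equiv0$ and $U=\E[\phi]$, and let $\Omega$ be the convex hull of the support of $\phi$. Every $T\in\T[\phi]$ is nonnegative on $\Omega$, whereas at each point outside $\Omega$ some $T\in\T[\phi]$ is negative. Thus $U=0$ outside $\Omega$, and $\varrho=U^{1/\sigma}$ is concave and upper semicontinuous on $\Omega$, and positive in its interior. The affine functions which support $\varrho$ at interior points belong to $\T[\phi]$.

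If $\phi$ is continuous, then $U=0$ on $\partial\Omega$, and so $U$ is continuous. Indeed, let $A$ be a nonconstant affine function, nonnegative on $\Omega$ and vanishing at a given boundary point. For every $\delta>0$ we have $\delta+nA\in\T[\phi]$ when $n$ is large.

Given $T\in\T[\phi]$, the contact set $Z_T=\{x\in\Omega:\varrho(x)=T(x)\}$ is compact and convex. On it we define
\begin{equation}\label{eq:H}
H_T(x)=\PV\int k(y-x)\,T(y)\,\big(U(y)-U(x)\big)\,dy.
\end{equation}
To relate this function to Section \ref{sect-barriers}, let $\zeta\ge0$ be smooth and convex, vanishing in a neighbourhood of $\Omega$, with bounded first and second derivatives and a large slope at infinity. Then $g=T-\zeta$ is admissible, and $U\le g_+^\sigma$. With $\alpha=\sigma$ we have
\begin{equation}\label{eq:HFG}
H_T=F-G_0[U]\qquad\text{on }Z_T.
\end{equation}
In particular, $H_T:Z_T\to[-\infty,\infty)$ is well defined and upper semicontinuous. The next result, proved in Appendix A, expresses that $H_T$ is concave.

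\begin{Lemma}\label{lem:concave}
Let $x_0\in Z_T$ with $T(x_0)>0$, and let $A_0>H_T(x_0)$ be a real number. There is an affine function $A$ such that $A(x_0)=A_0$ and $A>H_T$ on $Z_T$.
\end{Lemma}

\noindent\emph{Proof of Theorem \ref{th:envelope}. } Let $\phi=\max\{u_1,u_2\}$, which we may assume nontrivial. We use the above notation at each time. The sets $\Omega(t)$ are locally bounded by Proposition \ref{prop:first.rate}. Fix $\delta>0$ and put
$$
m_\delta(t)=\int(U(x,t)-\delta)_+\,dx.
$$

\noindent{\sc Step 1:} \emph{semicontinuity in time.} Let $t_0\ge0$ and $T\in\T[\phi(t_0)]$. Corollary \ref{cor:short}-(i), applied to $T-\zeta$, gives
\begin{equation}\label{eq:short}
U(\cdot,t)\le\big(T+C(t-t_0)\big)_+^\sigma,\qquad0\le t-t_0\le1/C.
\end{equation}
The constant is uniform when $T$ ranges over a bounded set of affine functions. In particular,
\begin{equation}\label{eq:usc}
\limsup_{t\downarrow t_0}U(x,t)\le U(x,t_0)\qquad\text{for every }x.
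\end{equation}

On the other hand, $U(x,\cdot)$ is lower semicontinuous at each $t_0>0$. We only need to check this for $x$ in the interior of $\Omega(t_0)$. By continuity of $\phi$, a fixed ball around $x$ lies in $\Omega(t)$ for $t$ near $t_0$. Take $t_j\to t_0$ and $T_j\in\T[\phi(t_j)]$ supporting $\varrho(\cdot,t_j)$ at $x$. These functions are nonnegative on the ball and bounded at $x$, so they form a bounded set. Their limit points belong to $\T[\phi(t_0)]$, whence $\liminf\varrho(x,t_j)\ge\varrho(x,t_0)$. By Fatou's lemma, $m_\delta$ is lower semicontinuous in $(0,\infty)$.

\medskip

\noindent{\sc Step 2:} \emph{the envelope is a subsolution.} Let $t_0>0$, and let $T$ support $\varrho(\cdot,t_0)$ at an interior point $x_0$ of $\Omega(t_0)$. We claim that
\begin{equation}\label{eq:dini}
\limsup_{t\downarrow t_0}\frac{\varrho(x_0,t)-\varrho(x_0,t_0)}{t-t_0}\le\frac1\sigma H_T(x_0).
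\end{equation}
Take $A_0$ and $A$ as in Lemma \ref{lem:concave}, and set
$$
g=T+\frac{t-t_0}\sigma A-\zeta,\qquad b=g_+^\sigma.
$$
We check that $Z=Z_T$ is allowed in Corollary \ref{cor:short}-(ii). Suppose that $u_i(x_j,t_j)>b(x_j,t_j)$, with $x_j\to x$ and $t_j\downarrow t_0$. By \eqref{eq:short}, for each $T'\in\T[\phi(t_0)]$ we have $T'(x_j)+C(t_j-t_0)>g_+(x_j,t_j)$ if $j$ is large. Hence $T'(x)\ge g_+(x,t_0)\ge0$. As $T'$ is arbitrary, this implies first that $x\in\Omega(t_0)$, and then that $\varrho(x,t_0)\ge T(x)$. So $x\in Z_T$.

At time $t_0$ we have $u_i\le U$. Therefore, by \eqref{eq:HFG},
$$
\sigma\,\partial_tg=A>H_T=F-G_0[U]\ge F-G_0[u_i]\qquad\text{on }Z_T.
$$
Thus $u_1,u_2\le b$ for a short time, and consequently $T+(t-t_0)A/\sigma\in\T[\phi(t)]$. Evaluating at $x_0$ and letting $A_0$ decrease to $H_T(x_0)$, we obtain \eqref{eq:dini}.

\medskip

\noindent{\sc Step 3:} \emph{integration.} The set $Q=\{U(\cdot,t_0)\ge\delta/2\}$ is a compact subset of the interior of $\Omega(t_0)$. By \eqref{eq:short} and a finite covering argument, $U(\cdot,t)\le\delta$ outside $Q$ when $t-t_0\ge0$ is small. The supporting functions at points of $Q$ form a bounded set. So \eqref{eq:short} also bounds the difference quotients in \eqref{eq:dini} from above, uniformly on $Q$, and we may use Fatou's lemma.

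Let $T_x$ be the tangent plane to $\varrho(\cdot,t_0)$ at $x$, which exists almost everywhere. At almost every point of $\{U(\cdot,t_0)=\delta\}$ this plane is horizontal, and then $H_{T_x}(x)\le0$. Hence
\begin{equation}\label{eq:dini.mass}
\limsup_{t\downarrow t_0}\frac{m_\delta(t)-m_\delta(t_0)}{t-t_0}\le\int_{\{U>\delta\}}\varrho^{\sigma-1}(x)H_{T_x}(x)\,dx,
\end{equation}
where the right-hand side is evaluated at time $t_0$.

In the interior of $\Omega$ the function $U$ is locally Lipschitz, and its gradient has locally bounded variation. So the second differences $U(\cdot+z)+U(\cdot-z)-2U$ are $O(|z|^2)$ in $L^1_{\rm loc}$ there. It follows that, in this open set, the principal value defining $\Lambda^\sigma U$ converges a.e.\ and in $L^1_{\rm loc}$, the field $\D U$ is continuous, and $\nabla\cdot\D U=-\Lambda^\sigma U$. By \eqref{eq:H}, the integrand in \eqref{eq:dini.mass} equals $\nabla U\cdot\D U-U\Lambda^\sigma U$. Integrating by parts against $(U-\delta)_+$, we find that the integral is
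$$
-\delta\int_{\{U>\delta\}}\Lambda^\sigma U=-\delta\int_{\{U>\delta\}}\int_{\{U\le\delta\}}k(y-x)\big(U(x)-U(y)\big)\,dy\,dx\le0.
$$

A lower semicontinuous function whose upper right derivative is everywhere nonpositive does not increase. Thus $m_\delta$ is non-increasing in $(0,\infty)$. Letting $\delta\to0$, the same holds for $\int U$. The time $t=0$ is included by \eqref{eq:usc} and Fatou's lemma. \qed

\noindent\emph{Proof of Theorem \ref{th:uniqueness}. } Let $u$ and $\widetilde u$ be any weak solutions with data $f$ and $\widetilde f\le f$, and let $U$ be the envelope of their maximum. Since $\E[f]=f$ a.e., Theorem \ref{th:envelope} gives
$$
\int U(x,t)\,dx\le\int f(x)\,dx=\int u(x,t)\,dx.
$$
But $U\ge u$, so $U=u$. This proves (i) and (ii). If $\widetilde f=f$ the roles of both solutions can be exchanged, and $u=\widetilde u$. \qed

\noindent\emph{Remark. } For any two weak solutions, with data $f_1$ and $f_2$, we have $|u_1-u_2|\le2U-u_1-u_2$. Hence
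$$
\sup_{t\ge0}\|u_1(\cdot,t)-u_2(\cdot,t)\|_1\le\int\big(2\,\E[\max\{f_1,f_2\}]-f_1-f_2\big).
$$
This is a stability estimate, uniform in time, around root concave solutions.

\section{Asymptotic behaviour}\label{sect-asymptotics}

The center of mass is conserved, because the support is compact and $\int u\,\D u=0$. We place it at the origin, normalize the mass as before, and work with the rescaled function $v$ of \eqref{eq:rescaling}. Our aim is to raise the exponent $\gamma_0$ in Proposition \ref{prop:first.rate} to
$$
\lambda=\frac{2(N+\sigma)}{N+2}.
$$
Notice that $\exp(-\lambda\tau)$ is comparable to $t^{-2/(N+2)}$ for $t\ge1$.

The relevant weight and linear operator are
$$
W=\partial_\varepsilon V_\varepsilon\big|_{\varepsilon=0}=\frac{a\sigma}2(1-|x|^2)^{\sigma/2-1}\chi_{B_1},\qquad\mathcal LP=-K\,\nabla\cdot(V_0\nabla P).
$$
The following lemma is proved in Appendix B.

\begin{Lemma}\label{lem:spectrum}
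The space of polynomials has a basis $\mathcal P$, orthogonal in $L^2(W\,dx)$ and containing $1,x_1,\dots,x_N$ and $x_1^2-x_2^2$, such that $\mathcal LP=\lambda_PP$ in $B_1$ for every $P\in\mathcal P$. If $P\in\mathcal P$ has degree at least two, then $\lambda_P\ge\lambda$. Equality holds for $P=x_1^2-x_2^2$.
\end{Lemma}

We consider the moments $m_P=\int P\,(v-V_0)$, $P\in\mathcal P$. Those of degree zero and one vanish by our normalizations. We first show that the others satisfy linear equations, up to a superlinear error in the excess.

\begin{Lemma}\label{lem:moments}
Let $P\in\mathcal P$ have degree at least two, and let $\theta=(2-\sigma)/N$. As long as $e(\tau)\le1$,
\begin{equation}\label{eq:moments}
|m_P|\le C_P\,e(\tau),\qquad|m_P'+\lambda_Pm_P|\le C_P\,e(\tau)^{1+\theta}.
\end{equation}
\end{Lemma}

\noindent{\it Proof. } Fix a time, and put $\varepsilon=e(\tau)$ and $\mu=V_\varepsilon-v$. Then $0\le\mu\le C$ and $\int\mu\le C\varepsilon$. By scaling, $\int PV_\varepsilon$ is a smooth function of $\varepsilon$, and its derivative at zero is $\int PW=0$. Hence
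\begin{equation}\label{eq:Pmu}
\int P\mu=-m_P+O(\varepsilon^2),
\end{equation}
which gives the first estimate.

On the support of $V_\varepsilon$ we have $\D v+x=-\D\mu$. Using \eqref{eq:v},
$$
m_P'=\int v\,\nabla P\cdot\D\mu=-\int\mu\,K\nabla\cdot(V_\varepsilon\nabla P)-\int\mu\,\nabla P\cdot\D\mu.
$$
Let $R^2=1+\varepsilon$. In $B_R$ the function $-K\nabla\cdot(V_\varepsilon\nabla P)$ equals $\mathcal L[P(R\,\cdot)](x/R)$, which is $\lambda_PP+O(\varepsilon)$. By \eqref{eq:Pmu}, the first term is then $-\lambda_Pm_P+O(\varepsilon^2)$. After symmetrization, the absolute value of the second one is
$$
\frac1{2\sigma}\Big|\iint k(y-x)\big(\nabla P(x)-\nabla P(y)\big)\cdot(y-x)\,\mu(x)\mu(y)\Big|\le C\iint\frac{\mu(x)\mu(y)}{|x-y|^{N+\sigma-2}}.
$$
This is at most $C\|\mu\|_1^{1+\theta}\|\mu\|_\infty^{1-\theta}$. \qed

Conversely, finitely many moments control the excess. If they are small, the missing mass $V_\varepsilon-v$ is spread over the whole ball, and the singularity of the kernel makes $I_\varepsilon[v]/\varepsilon$ large.

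\begin{Lemma}\label{lem:gain}
There are $\eta>0$ and a finite set $\mathcal P_0\subset\mathcal P$, depending only on $N$ and $\sigma$, with the following property. If $0<\varepsilon\le\eta$, $0\le v\le V_\varepsilon$, and $|m_P|\le\eta\varepsilon$ for all $P\in\mathcal P_0$, then
$$
I_\varepsilon[v](x)>\frac\sigma2\,\lambda\varepsilon\qquad\text{for all }|x|^2\le1+\varepsilon.
$$
\end{Lemma}

\noindent{\it Proof. } Otherwise there are $\varepsilon_j\to0$, functions $v_j$ and points $x_j\to x$, $|x|\le1$, for which the conclusion fails, while each moment of $v_j-V_0$ is $o(\varepsilon_j)$. The nonnegative functions $(V_{\varepsilon_j}-v_j)/\varepsilon_j$ have uniformly bounded supports, and their moments converge to those of $W$. So they converge weakly, as measures, to $W$.

We replace $k$ by the continuous kernel $\min\{k,n\}$, let $j\to\infty$, and then let $n\to\infty$. The result is
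$$
\int k(y-x)\,(1-x\cdot y)\,W(y)\,dy\le\frac\sigma2\,\lambda.
$$
However, this integral diverges. That is clear if $|x|<1$. If $|x|=1$, the integrand is at least $c|x-y|^{-N-\sigma/2}$ in a truncated cone with vertex $x$ pointing towards the origin. \qed

\noindent\emph{Proof of Theorem \ref{th:rate}. } {\sc Step 1:} \emph{decay of the excess.} Let us call $\gamma>0$ a valid exponent if there are $C,\varepsilon_*>0$, depending only on $N$, $\sigma$ and $\gamma$, such that $e(\tau_0)\le\varepsilon_*$ implies
\begin{equation}\label{eq:valid}
e(\tau)\le C\,e(\tau_0)\exp\big(-\gamma(\tau-\tau_0)\big),\qquad\tau\ge\tau_0.
\end{equation}
By Proposition \ref{prop:first.rate}, $\gamma_0$ is valid, and the case $e(\tau_0)=0$ is trivial.

Suppose that $\gamma$ is valid, and let $0<\gamma'\le\lambda$ with $\gamma'<(1+\theta)\gamma$. Integrating \eqref{eq:moments} and using $\lambda_P\ge\gamma'$, we get
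$$
|m_P(\tau)|\le C_1\,e(\tau_0)\exp\big(-\gamma'(\tau-\tau_0)\big),\qquad P\in\mathcal P_0.
$$
Take
$$
\varepsilon(\tau)=\max\{1,C_1/\eta\}\,e(\tau_0)\exp\big(-\gamma'(\tau-\tau_0)\big).
$$
If $e(\tau_0)$ is small enough, then $\varepsilon\le\eta$, and Lemma \ref{lem:gain} yields \eqref{eq:I.hyp}. Corollary \ref{cor:barenblatt} gives $e(\tau)\le\varepsilon(\tau)$, so $\gamma'$ is valid. After finitely many steps we find that $\lambda$ is valid. Since $e(\tau)\to0$ for every solution, we conclude that $e(\tau)\le C\exp(-\lambda\tau)$.

\medskip

\noindent{\sc Step 2:} \emph{the original variables.} For $t\ge1$ we have proved that
$$
u(x,t)\le\frac a{(N+\sigma)t}\Big(\big(1+Ct^{-\frac2{N+2}}\big)L^2-|x|^2\Big)_+^{\sigma/2}.
$$
With our normalization $L=R_M(t)(1+O(1/t))$. This gives (i) and (iii). Both $u$ and $\U_M$ lie below $\U_{M(t)}$ and have mass $M$. Hence their $L^1$ distance is at most $2(M(t)-M)$, which is (ii).

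\medskip

\noindent{\sc Step 3:} \emph{optimality.} For small $\delta>0$ let
$$
f(x)=V_0\big((1+\delta)^{-1}x_1,(1+\delta)x_2,x_3,\dots,x_N\big),\qquad P=x_1^2-x_2^2.
$$
Then $e(0)\le C\delta$ and $m_P(0)\ge c\delta$. By \eqref{eq:moments}, and \eqref{eq:valid} with $\gamma=\lambda$,
$$
\exp(\lambda\tau)\,m_P(\tau)\ge c\delta-C\delta^{1+\theta}\ge c\delta/2\qquad\text{for all }\tau\ge0.
$$
The supports are uniformly bounded, so $\|v-V_0\|_1\ge c'\exp(-\lambda\tau)$. Finally, $L^{-N}V_0(x/L)$ differs from $\U_M$ by $O(1/t)$ in $L^1$, which is negligible in comparison. \qed

\section*{Appendix A: A concavity lemma}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

We write $H_T$ in terms of a weighted volume of the convex body
$$
\mathcal C=\{(x,h)\in\R^{N+1}:\ x\in\Omega,\ 0\le h\le\varrho(x)\}.
$$
The argument then uses radial functions, in the manner of the dual Brunn--Minkowski theory \cite{Lutwak}.

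\medskip

\noindent\emph{Proof of Lemma \ref{lem:concave}. } Let $\xi=\nabla T$ and $Z^+=Z_T\cap\{T>0\}$.

\medskip

\noindent{\sc Step 1:} \emph{$H_T$ is concave on $Z^+$.} For $x\in Z^+$ put $\mathcal C_x=(\mathcal C-(x,0))/T(x)$. This body contains the origin. Its height function $h_x(z)=\varrho(x+T(x)z)/T(x)$ satisfies $h_x(0)=1$. A change of variables in \eqref{eq:H} gives
\begin{equation}\label{eq:Psi}
H_T(x)=T(x)\Psi(\mathcal C_x),\qquad\Psi(\mathcal C_x)=\PV\int k(z)(1+\xi\cdot z)\big(h_x(z)^\sigma-1\big)\,dz.
\end{equation}
Let $x=s_1x_1+s_2x_2$ be a convex combination of points of $Z^+$. Since $\mathcal C$ is convex,
\begin{equation}\label{eq:minkowski}
\mathcal C_x=\vartheta_1\mathcal C_{x_1}+\vartheta_2\mathcal C_{x_2},\qquad\vartheta_i=\frac{s_iT(x_i)}{T(x)},\qquad\vartheta_1+\vartheta_2=1.
\end{equation}
For $R$ large, these three bodies lie in $\mathcal C_*=\{|z|\le R,\ 0\le h\le1+\xi\cdot z\}$. The number $\Psi(\mathcal C_*)$, defined by the same formula, is finite, and
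$$
\Psi(\mathcal C_x)=\Psi(\mathcal C_*)-\sigma\int_{\mathcal C_*\setminus\mathcal C_x}k(z)(1+\xi\cdot z)h^{\sigma-1}\,dz\,dh.
$$

We use polar coordinates $(z,h)=r\omega$, with $\omega=(\omega',\omega_{N+1})$ in the upper unit hemisphere. Let $r_x(\omega)=\max\{r:r\omega\in\mathcal C_x\}$, and define $r_*$ in the same way. The last integral becomes
$$
\int k(\omega')\,\omega_{N+1}^{\sigma-1}\int_{r_x(\omega)}^{r_*(\omega)}\Big(\frac1r+\xi\cdot\omega'\Big)\,dr\,d\omega.
$$
The inner integrand is nonnegative and decreasing for $0<r<r_*$. So the inner integral is a non-increasing convex function of $r_x$, with values in $[0,\infty]$. By \eqref{eq:minkowski}, $r_x\ge\vartheta_1r_{x_1}+\vartheta_2r_{x_2}$. Therefore
$$
\Psi(\mathcal C_x)\ge\vartheta_1\Psi(\mathcal C_{x_1})+\vartheta_2\Psi(\mathcal C_{x_2}).
$$
In view of \eqref{eq:Psi}, this says that $H_T(x)\ge s_1H_T(x_1)+s_2H_T(x_2)$.

\medskip

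\noindent{\sc Step 2:} \emph{points where $T=0$.} Recall that $H_T$ is upper semicontinuous, hence bounded above. If $H_T=-\infty$ on all of $Z^+$, then $A=C-nT$ has the required properties for suitable constants $C$ and $n$.

Otherwise, fix $x_2\in Z^+$ with $H_T(x_2)$ finite. Let $x_1\in Z_T$ with $T(x_1)=0$, and for $0<s<1$ put
$$
x_s=x_1+s(x_2-x_1),\qquad U_s(y)=s^\sigma U\big(x_1+(y-x_1)/s\big).
$$
By concavity $U_s\le U$, with equality at $x_s$. Since $T$ is homogeneous of degree one about $x_1$, scaling gives
$$
H_T(x_s)=sH_T(x_2)+\int k(y-x_s)\,T(y)\,(U-U_s)(y)\,dy.
$$
The integrand is nonnegative, and $U_s\to0$ as $s\to0$. Fatou's lemma shows that $\liminf_{s\to0}H_T(x_s)\ge H_T(x_1)$. The same inequality holds when $x_1\in Z^+$, by Step 1.

Thus we may move any two points of $Z_T$ slightly towards $x_2$, apply Step 1, and pass to the limit using upper semicontinuity. It follows that $H_T$ is concave on all of $Z_T$. An upper semicontinuous concave function on a compact convex set is the infimum of its affine majorants, and the lemma follows. \qed

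\section*{Appendix B: The linearized operator}
\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

Let $Y$ be a homogeneous harmonic polynomial of degree $l$, and put
$$
P(x)=Y(x)\,P_n^{(\alpha/2,\,N/2+l-1)}(2|x|^2-1),\qquad j=n+l,
$$
where the second factor is a Jacobi polynomial. Dyda, Kuznetsov and Kwa\'snicki \cite{dkk} proved that, for $\alpha>0$ and $|x|<1$,
\begin{equation}\label{eq:dkk}
(-\Delta)^{\alpha/2}\big[(1-|x|^2)_+^{\alpha/2}P\big]=\frac{2^\alpha\,\Gamma(1+\frac\alpha2+n)\,\Gamma(\frac{N+\alpha}2+j)}{n!\;\Gamma(\frac N2+j)}\,P.
\end{equation}
Since $N\ge2$, both sides are analytic in $\alpha$ for ${\rm Re}\,\alpha>-2$. For the left-hand side, this is seen by splitting the function into a smooth part and a part which vanishes near $x$. So the formula holds for $\alpha=\sigma-2$, when the operator is $K$.

\medskip

\noindent\emph{Proof of Lemma \ref{lem:spectrum}. } We take $\alpha=\sigma-2$. When $n\ge0$ and $Y$ runs over an orthogonal basis of spherical harmonics, the above polynomials form an orthogonal basis for the weight $W$. We have
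$$
-\nabla\cdot(V_0\nabla P)=\frac2\sigma\,W\,\big(\sigma x\cdot\nabla P-(1-|x|^2)\Delta P\big).
$$
The operator in parentheses is symmetric in $L^2(W\,dx)$, and it preserves the span of $Y,|x|^2Y,\dots,|x|^{2n}Y$ for every $n$. Hence $P$ is an eigenfunction. The leading term shows that the eigenvalue is $2n(2j+N+\sigma-2)+\sigma l$.

Combining this with \eqref{eq:dkk}, we get $\mathcal LP=\lambda_{n,l}P$ in $B_1$, where
$$
\lambda_{n,l}=\frac{2n(2j+N+\sigma-2)+\sigma l}\sigma\;\frac{\Gamma(\frac\sigma2+n)}{n!\,\Gamma(\frac\sigma2)}\;\frac{q_j}{q_1},\qquad q_j=\frac{\Gamma(\frac{N+\sigma}2+j-1)}{\Gamma(\frac N2+j)}.
$$
Note that $q_{j+1}/q_j=(2j+N+\sigma-2)/(2j+N)$.

For $n=0$ we find $\lambda_{0,l}=lq_l/q_1$. This sequence is increasing, with $\lambda_{0,1}=1$ and $\lambda_{0,2}=2(N+\sigma)/(N+2)=\lambda$.

For $n\ge1$ we drop the term $\sigma l$. The sequence $(2j+N+\sigma-2)q_j$ is increasing, and
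$$
\frac{2n}\sigma\,\frac{\Gamma(\frac\sigma2+n)}{n!\,\Gamma(\frac\sigma2)}=\prod_{i=1}^{n-1}\Big(1+\frac\sigma{2i}\Big)\ge1.
$$
Therefore $\lambda_{n,l}\ge N+\sigma>\lambda$. \qed

\end{document}
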